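\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\oo}{\mathfrak o}
\newcommand{\kk}{\mathfrak k}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\prj}{pr}
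\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[The Jantzen filtration for arbitrary parameters]
{The Jantzen filtration on induced modules for degenerate affine Hecke algebras with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the degenerate affine Hecke algebra of a finite real reflection group, with arbitrary complex parameters. We study the Jantzen filtration, in any real dominant direction, on the module induced from any simple module of a parabolic subalgebra. We prove that (i) its layers are semisimple, (ii) it does not depend on the direction, and (iii) the multiplicities in its layers are graded decomposition numbers. The same results hold for affine Hecke algebras with positive parameters, or with a single parameter $q\neq-1$. The proof uses no algebraic geometry. It derives Hodge--Riemann relations from the concavity of a sum of logarithms of Gram determinants.
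\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns Rogawski's conjecture \cite{Ro} on the Jantzen filtration, which Suzuki \cite{Su} proved for the degenerate affine Hecke algebra of $GL_\ell$. We prove a form of it for all finite real reflection groups, all parameters, and all modules induced from simple modules.

We first recall the problem. Let $H$ be a degenerate affine Hecke algebra, $H_J$ a parabolic subalgebra, $\sigma$ a simple $H_J$-module, and $X=H\otimes_{H_J}\sigma$. Deforming $\sigma$ in a direction $\eta$ gives a filtration $\{X^j\}$ on $X$. When $X$ is a standard module, the layers $\gr_jX=X^j/X^{j+1}$ are expected to be semisimple, with multiplicities given by Kazhdan--Lusztig polynomials (\cite{Ro}, \cite[Conjecture 6.2.2]{BC}).

In type $A$ this was announced by Ginzburg \cite{Gi}. Suzuki deduced it from the theorem of Beilinson--Bernstein \cite{BB} on Verma modules. A geometric method due to Grojnowski was developed by Fujita--Hernandez \cite{FH}. The strongest results known to us are two recent ones, both obtained by geometry. Ciubotaru \cite{Ci} proved the conjecture for standard modules with real central character, for Weyl groups with equal parameters and rational dominant $\eta$. Droschl \cite{Dr} proved that the layers are semisimple for the product of two arbitrary irreducible representations of $p$-adic general linear groups.

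In the present paper the reflection group need not be crystallographic, the parameters and the central character are arbitrary complex, $\sigma$ is any simple module, and $\eta$ is any real dominant direction. The completion of $H$ at a central character is the completion of an explicit graded algebra, over which $X$ and the simple modules $L$ carry natural gradings. We prove (Theorem \ref{th;main}) that $\{X^j\}$ is independent of $\eta$ and that
\begin{gather*}
\gr_jX\ \text{ is semisimple},\tag{a}\\
[\gr_jX:L]=[X:L\bra j\ket],\tag{b}
\end{gather*}
where the right side of (b) is the graded multiplicity of $L$ shifted by $j$. The theorem also covers affine Hecke algebras with positive parameters, and those with one parameter $q\neq-1$, roots of unity included.

The proof goes as follows. We twist the contravariant form by $e^\xi$, with $\xi$ in the dominant chamber, and ask for which $\xi$ it satisfies the Hodge--Riemann relations. On this locus a sum of logarithms of Gram determinants is concave. The key point is that the relations of $H$ bound the normal derivatives of this function on the walls, so that after a linear correction it stays concave when reflected. Hence the components of the reflected locus are convex. For a principal series module, a computation at infinity shows that the locus reaches every wall, so it is the whole chamber. The general case follows by taking limits.

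Several ingredients are borrowed. The graded presentation follows \cite{Lu,BK,Rou,De,Liu}. The use of Hodge--Riemann relations for Jantzen filtrations is due to Williamson \cite{Wi}, building on \cite{EW} and on work of Soergel and K\"ubel. Our positivity condition is modelled on nilpotent orbits \cite{Sch,CKS}. The derivative formulas in \S\ref{s;pol} are forms of Griffiths' curvature formulas, \S\ref{ss;ss} adapts the classical proof of semisimplicity for variations of Hodge structure, and the convexity step is a real analogue of Bochner's tube theorem. We prove all that we use of these.

We obtain the following applications.

\smallskip\noindent
(i) The multiplicities in the layers satisfy an explicit character identity, in which the graded character of a simple module is read off from Jordan blocks (\S\ref{ss;mult}).

\smallskip\noindent
(ii) The leading term of the intertwining operator on $X$ has semisimple image. For standard modules the multiplicities have the shape of Kazhdan--Lusztig polynomials (\S\ref{ss;std}).

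\smallskip\noindent
(iii) In the real case the Hermitian forms on the multiplicity spaces of the layers are definite, with alternating signs (\S\ref{ss;sign}).

\smallskip
What is not proved here is listed in \S\ref{ss;limits}.

\section{Notation and definitions}

\subsection{Root systems}
Let $V$ be a Euclidean space and $R\subset V$ a reduced root system, which need not be crystallographic or span $V$. Let $R^+$, $\Pi$, $W$ and $C$ be the positive roots, the simple roots, the reflection group and the closed dominant chamber. When $\al\in\Pi$ is understood we write $s=s_\al$. Fix $\rho\in V$ with $\bra\rho,\al\ket=1$ for all $\al\in\Pi$. Put $S=\mathrm{Sym}(V_\C)$, regarded as the ring of polynomial functions on $V_\C$.

For $J\subseteq\Pi$ we have $R_J$, $W_J$ and the set $W^J$ of shortest representatives of $W/W_J$. We call $\eta\in V$ \emph{$J$-dominant} if $\bra\eta,\al\ket$ is zero for $\al\in J$ and positive for $\al\in\Pi\setminus J$. For such $\eta$ and the Bruhat order,
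\begin{equation}\label{eq;bruhat}
y<w\text{ in }W^J\ \Longrightarrow\ y\eta-w\eta\in\textstyle\sum_{\al\in\Pi}\mathbb R_{\ge0}\al\setminus\{0\}.
\end{equation}

\subsection{Hecke algebras}
We treat two cases together. In each there are a $W$-variety $\cT$ with coordinate ring $\cS$, and rational functions $c_\al$ $(\al\in R)$.

\smallskip\noindent
(D) $\cT=V_\C$, $\cS=S$ and $c_\al=(\al-k_\al)/\al$, where $k:R\to\C$ is any $W$-invariant function.

\smallskip\noindent
(A) $R$ belongs to a root datum with lattice $\Lambda\subset V$, $\cT=\Hom(\Lambda,\C^\times)$, $\cS=\bigoplus_{x\in\Lambda}\C\theta_x$ and
$$c_\al=(a_\al\theta_\al-1)(b_\al\theta_\al+1)/(\theta_\al^2-1).$$
Here $a,b:R\to\C^\times$ are $W$-invariant, and $b_\al=1$ unless $\al^\vee\in2\Lambda^*$.

\smallskip
Let $H$ be the subalgebra of $\Frac(\cS)\rtimes W$ generated by $\cS$ and the elements $T_s=c_\al(s-1)$, $\al\in\Pi$. In case (D) this is the degenerate affine Hecke algebra: the elements $1+T_s$ generate a copy of $\C[W]$, and
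$(1+T_s)x-s(x)(1+T_s)=k_\al\bra x,\al^\vee\ket$ for $x\in V$.
In case (A) it is the affine Hecke algebra with parameters $q_\al=a_\al b_\al$. In both cases the products $T_w$ along chosen reduced expressions form a basis of $H$ as a left or right $\cS$-module \cite{Lu,KR}. Let $H_J$ be the subalgebra generated by $\cS$ and the $T_s$ with $\al\in J$.

For $\mu\in\cT$ we identify the completed local ring at $\mu$ with the completion $\hat S$ of $S$ at $0$, by $x\mapsto x(\mu)+x$ or $\theta_x\mapsto\theta_x(\mu)e^x$. Then $c_\al$ becomes $\al^{m(\al,\mu)}$ times an invertible power series in $\al$, where $m(\al,\mu)\in\Z$ and $m(w\al,w\mu)=m(\al,\mu)$. Put $d(\al,\mu)=m(\al,\mu)+m(-\al,\mu)$. We assume throughout that
\begin{equation}\label{eq;hyp}
d(\al,\mu)\le1\quad\text{for all }\al\in R,\ \mu\in\cT.
\end{equation}
\emph{This is automatic in case} (D). In case (A) it holds if all $a_\al,b_\al$ are positive, or if $b_\al=1$ and $a_\al\neq-1$ for all $\al$. The poles of $c_\al$ are simple and are fixed by $s_\al$. So the pair $(m(\al,\mu),m(-\al,\mu))$ is one of
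$$(-1,-1),\quad(0,0),\quad(1,0),\quad(0,1).$$
We have $s_\al\mu=\mu$ in the first case and $s_\al\mu\neq\mu$ in the last two.

\subsection{The Jantzen filtration}
Let $\sigma$ be a simple $H_J$-module and let $\eta$ be $J$-dominant. Put $\oo=\C[[t]]$ and $\kk=\C((t))$. Let $\sigma_\oo$ be $\sigma\otimes\oo$ with the action twisted by $x\mapsto x+t\bra x,\eta\ket$, or by $\theta_x\mapsto e^{t\bra x,\eta\ket}\theta_x$, the $T_s$ being fixed. Put
$$X=H\otimes_{H_J}\sigma,\qquad X_\oo=H\otimes_{H_J}\sigma_\oo,\qquad X_\kk=X_\oo\otimes_\oo\kk.$$
Since the stabilizer of $\eta$ is $W_J$, the subspace $\sigma_\kk$ is a sum of generalized $\cS$-weight spaces of $X_\kk$. The projection $\prj:X_\kk\to\sigma_\kk$ along the other ones is $H_J$-linear.

\begin{df}
For $j\in\Z$ put $X^j_\oo=\{v\in X_\oo\mid\prj(Hv)\subseteq t^j\sigma_\oo\}$. The images $X^j\subseteq X$ form the \emph{Jantzen filtration} in the direction $\eta$.
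\end{df}

\begin{rem}
The map $v\mapsto(h\mapsto\prj(hv))$ is the intertwining operator $X_\kk\to\Hom_{H_J}(H,\sigma_\kk)$, which is unique up to a scalar. So, up to a shift of the index, this is the usual filtration by the order of vanishing of the intertwining operator or of the contravariant form.
\end{rem}

\section{The graded algebra $A$ and its representations}

\subsection{Construction}
Fix a finite $W$-stable set $\cO\subset\cT$. Completing $H$ along the corresponding ideal of its central subalgebra $\cS^W$, we obtain
$$\hat H=\bigoplus_{w\in W,\ \mu\in\cO}T_w\hat Se_\mu\ \subset\ \Bigl(\bigoplus_{\mu\in\cO}\Frac(\hat S)e_\mu\Bigr)\rtimes W,$$
where the $e_\mu$ are orthogonal idempotents with $we_\mu=e_{w\mu}w$. From now on $x\in V$ denotes the local coordinate $\sum_\mu xe_\mu$. For $\al\in\Pi$ put $\partial_\al=\al^{-1}(1-s)$ and
$$\tau_se_\mu=\begin{cases}\partial_\al e_\mu&\text{if }d(\al,\mu)=-2,\\ \al^{m(-\al,\mu)}se_\mu&\text{otherwise.}\end{cases}$$
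Let $A$ be the algebra generated by $V$, the $e_\mu$ and the $\tau_s$. Let $\tau_w$ be the product along a chosen reduced expression of $w$.

We define two gradings. The \emph{order} is given by $\ord x=1$ for $x\in V$ and $\ord w=\ord e_\mu=0$. Put $n(\mu)=\#\{\al\in R^+\mid m(\al,\mu)=1\}$. The \emph{degree} of a homogeneous $a\in e_{\mu'}Ae_\mu$ is $\deg a=2\ord a+n(\mu)-n(\mu')$. Thus
$$\deg x=2,\qquad\ord\tau_se_\mu=m(-\al,\mu),\qquad\deg\tau_se_\mu=d(\al,\mu).$$

\begin{lem}\label{lem;basis}
For any choice of reduced expressions we have $\hat H=\bigoplus\tau_w\hat Se_\mu$ and $A=\bigoplus\tau_wSe_\mu$. For $x\in V$, the element $x\tau_w-\tau_ww^{-1}(x)$ lies in $\sum_{y<w,\,\mu}\tau_ySe_\mu$.
\end{lem}
\begin{proof}
If $d(\al,\mu)=-2$, then $T_se_\mu$ is a unit times $\tau_se_\mu$. Otherwise $c_\al$ is regular at $\mu$ and $s\mu$, and $T_se_\mu+c_\al e_\mu$ is a unit times $\tau_se_\mu$. So $A\subset\hat H$. The families $T_we_\mu$ and $\tau_we_\mu$ are both triangular in the elements $we_\mu$ for the Bruhat order, and their leading coefficients differ by units of $\hat S$. This gives the basis of $\hat H$. The coefficients in this basis of a homogeneous element of $A$ are homogeneous rational functions lying in $\hat S$, so they are polynomials. The last assertion follows from triangularity.
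\end{proof}

Let $A_J\subset A$ be the algebra obtained in the same way from $R_J$. The lemma gives $A=\bigoplus_{w\in W^J}\tau_wA_J$. Everything that we prove for $A$ applies to $A_J$.

Let $a\mapsto a^\circ$ be the conjugate-linear anti-involution of the crossed product which fixes $V$ and the $e_\mu$ and inverts the elements of $W$. Put
$$\omega=\sum_\mu e_\mu\prod_{\beta\in R^+,\ m(\beta,\mu)\neq0}(-\beta)^{-1},\qquad a^\dagger=\omega^{-1}a^\circ\omega.$$
Since $s$ permutes $R^+\setminus\{\al\}$, we find
\begin{equation}\label{eq;dagger}
(\tau_se_\mu)^\dagger=\begin{cases}-\tau_se_{s\mu}&\text{if }d(\al,\mu)=1,\\ \tau_se_{s\mu}&\text{otherwise.}\end{cases}
\end{equation}
So $\dagger$ is an anti-involution of $A$ which preserves the degree and restricts to that of $A_J$. A Hermitian form $Q$ on an $A$-module is \emph{contravariant} if $Q(av,v')=Q(v,a^\dagger v')$ for all $a\in A$.

\subsection{Simple modules and the main theorem}\label{ss;main}
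We call a finite-dimensional $A$-module \emph{nilpotent} if $V$ acts nilpotently on it. By Lemma \ref{lem;basis}, these are the finite-dimensional $H$-modules whose $\cS$-weights lie in $\cO$.

A simple nilpotent module $L$ is a module over the finite-dimensional graded algebra $A/S^W_+A$, where $S_+^W$ denotes the invariants without constant term. Hence $L$ has a grading by order, unique up to shift, and $A\to\bigoplus_L\End L$ is a graded surjection. We put $\deg=2\ord-n(\mu)+\text{const}$ on $e_\mu L$. A non-zero contravariant form on $L$ is unique up to a real scalar, hence homogeneous. When one exists, we choose the constant so that it pairs degree $i$ with degree $-i$. Let $L\bra j\ket$ be $L$ with all degrees raised by $j$.

Suppose that $\cO$ contains the weights of $\sigma$. By (i) below, applied to $R_J$, the module $\sigma$ has a normalized grading, and so $X=A\otimes_{A_J}\sigma$ is graded. The following theorem is proved in \S\ref{ss;proof}.

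\begin{thm}\label{th;main}
\textup{(i)} Every simple nilpotent module has a non-zero contravariant form.

\smallskip\noindent
Let $\sigma$ be any simple $H_J$-module and $\eta\in V$ any $J$-dominant vector.

\smallskip\noindent
\textup{(ii)} The Jantzen filtration on $X=H\otimes_{H_J}\sigma$ is finite, and every layer $\gr_jX$ is semisimple.

\smallskip\noindent
\textup{(iii)} The filtration does not depend on $\eta$.

\smallskip\noindent
\textup{(iv)} For every simple module $L$ we have $[\gr_jX:L]=[X:L\bra j\ket]$.
\end{thm}

\section{Polarized modules}\label{s;pol}

\subsection{The Hodge--Riemann condition}
Let $N$ be a finite-dimensional vector space with a finite increasing filtration $F$. A Hermitian form $B$ on $N$ \emph{satisfies HR} if it is non-degenerate on every $F_p$ and $(-1)^pB$ is positive definite on $N^p=F_p\cap F_{p-1}^\perp$. This is an open condition. A limit of forms satisfying HR satisfies HR if it is non-degenerate on every $F_p$. An orthogonal direct sum of filtered spaces satisfies HR if and only if each summand does.

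Fix $\delta_0>0$ with $\delta_0|\al|\le1/2$ for all $\al\in R$, and put
$$\Delta=\sum_\mu e_\mu\prod_{\beta\in R^+,\ m(\beta,\mu)=-1}(1+\beta).$$

\begin{df}
A \emph{triple} $(N,F,Q)$ consists of a finite-dimensional $A$-module, a finite filtration with $aF_p\subseteq F_{p+\ord a}$ for homogeneous $a\in A$, and a non-degenerate contravariant form. We require the joint eigenvalues of $V$ on $N$ to be points $\gamma\in V$ with $|\gamma|\le\delta_0$. The \emph{type} of the triple is the family of numbers $\dim e_\mu F_p$. For $\xi\in V$ put
$$Q_\xi(v,v')=Q(\Delta e^\xi v,v').$$
The triple is \emph{polarized} if $Q_\xi$ satisfies HR for every $\xi\in C$.
\end{df}

Suppose that $Q_\xi$ satisfies HR. Let $\Gamma$ act on $N^p$ by $(-1)^p$. Then $h_\xi=Q_\xi(\Gamma\cdot,\cdot)$ is positive definite. For an operator $b$, let $b^*$ and $\|b\|$ be its adjoint and its Hilbert--Schmidt norm for $h_\xi$. Let $b_i$ be the component of $b$ which maps each $N^p$ to $N^{p+i}$. If $b'$ is the $Q_\xi$-adjoint of $b$, then $(b_i)^*=(-1)^i(b')_{-i}$.

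An element $x\in V$ is $Q_\xi$-self-adjoint and has order $1$. Therefore
\begin{equation}\label{eq;x}
\begin{gathered}
x=x_1+x_0+x_{-1},\qquad x_0^*=x_0,\qquad x_1^*=-x_{-1},\\
\|x\|^2=\|x-2x_1\|^2=\tr x^2+4\|x_1\|^2.
\end{gathered}
\end{equation}
Let $\pi_p$ be the orthogonal projection onto $F_p$. Fix bases of the $F_p$ and put
$$\Phi(\xi)=\sum_p\log\bigl|\det Q_\xi|_{F_p}\bigr|,\qquad E=\sum_p\pi_p,$$
where $p$ runs over the smallest interval containing the jumps of $F$. Note that $[E,b_i]=-ib_i$.

\begin{lem}\label{lem;var}
Suppose that $Q_\xi$ satisfies HR, and let a dot denote the derivative with respect to $\xi$ in the direction $x\in V$. Then
$$\dot\Phi=\tr(Ex),\quad\ddot\Phi=-\|x_1\|^2,\quad\dot h=h((x-2x_1)\cdot,\cdot),\quad\dot x_1=[x_1^*,x_1].$$
\end{lem}
\begin{proof}
Let $B$ be a family of Hermitian forms with $\dot B=B(b\cdot,\cdot)$, and let $\pi$ be the $B$-orthogonal projection onto a fixed non-degenerate subspace $U$. Differentiation gives
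\begin{equation}\label{eq;proj}
\dot\pi=\pi b(1-\pi),\qquad\bigl(\log\bigl|\det B|_U\bigr|\bigr)^{\textstyle\cdot}=\tr(\pi b).
\end{equation}
For $B=Q_\xi$ we have $b=x$. Hence $\dot\Phi=\tr(Ex)$ and $\dot\pi_p=[\pi_p,x_{-1}]$. It follows that $\dot E=x_{-1}$, so $\ddot\Phi=\tr(x_{-1}x_1)=-\|x_1\|^2$. Also $\dot\Gamma=2\Gamma x_{-1}$, so $\dot h=h((\Gamma x\Gamma+2x_{-1})\cdot,\cdot)$, and $\Gamma x\Gamma+2x_{-1}=x-2x_1$. Finally, differentiating $x_1=\sum_p(\pi_{p+1}-\pi_p)x(\pi_p-\pi_{p-1})$ gives $\dot x_1=[x_1,x_{-1}]+[x_{-1},x]_1$, and the last term is zero.
\end{proof}

\begin{lem}\label{lem;wall}
Let $\al\in\Pi$, and suppose that $s\xi=\xi$ and $Q_\xi$ satisfies HR. For $i\in\{-2,0,1\}$ let $N_{(i)}$ be the sum of the $e_\mu N$ with $d(\al,\mu)=i$.

\smallskip\noindent
\textup{(i)} Put $\iota=1+(1-\al)\partial_\al$ on $N_{(-2)}$ and $\iota=s$ on $N_{(0)}$. Then $\iota$ is an $h_\xi$-unitary involution which preserves the decomposition into the $N^p$, and $\iota\al_1\iota=-\al_1$.

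\smallskip\noindent
\textup{(ii)} Put $u=\sum_{m(\al,\mu)=1}se_\mu$. On $N_{(1)}$ we have
$$\al=[u,u^\dagger],\qquad u=u_0+u_{-1},\qquad u^\dagger=u_0^*-u_{-1}^*.$$

\noindent
\textup{(iii)} The derivative of $\Phi$ at $\xi$ in the direction $\al$ is
$$D_\al\Phi=\tr(E\iota|_{N_{(-2)}})-\|u_{-1}\|^2\le\tr E.$$
\end{lem}
\begin{proof}
(i) On $N_{(-2)}$ we have $\iota=s+\partial_\al$, whence $\iota^2=1$ and $\iota\al\iota=2\iota-\al$. There $\Delta e^\xi=(1+\al)g$ with $g$ invariant under $s$, and $(1-\al^2)g$ commutes with $\partial_\al=\partial_\al^\dagger$. So $\iota$ is $Q_\xi$-self-adjoint. On $N_{(0)}$ the element $s=s^\dagger$ commutes with $\Delta e^\xi$, and $\iota\al\iota=-\al$. In both cases $\iota$ preserves $F$, so it preserves every $N^p$. The assertions follow.

(ii) The element $u$ commutes with $\Delta e^\xi$, so $u^\dagger$ is its $Q_\xi$-adjoint. Since $\ord u=0$ and $\ord u^\dagger=1$, only the stated components occur. By \eqref{eq;dagger} we have $u^\dagger u=-\al$ on $e_\mu N$ and $uu^\dagger=\al$ on $e_{s\mu}N$ when $m(\al,\mu)=1$. This gives $\al=[u,u^\dagger]$.

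(iii) We compute $\tr(E\al)$. As $\iota$ commutes with $E$, the formulas for $\iota\al\iota$ show that $N_{(-2)}$ contributes $\tr(E\iota)$ and $N_{(0)}$ contributes $0$. The space $N_{(1)}$ contributes $\tr([E,u]u^\dagger)=\tr(u_{-1}u^\dagger)=-\|u_{-1}\|^2$.
\end{proof}

\subsection{Concavity}
\begin{lem}\label{lem;reflect}
Let $G$ be relatively open in $C$, and let $f$ be smooth near $G$ with non-positive Hessian on $G$. Suppose that $D_\al f(\xi)\le0$ whenever $\al\in\Pi$, $\xi\in G$ and $s_\al\xi=\xi$. Then the $W$-invariant extension of $f|_G$ to the open set $WG\subseteq V$ is concave on every segment in $WG$.
\end{lem}
\begin{proof}
By continuity we may assume that the segment crosses the reflecting hyperplanes one at a time. Between two crossings the function is concave. At a crossing the tangential derivatives agree on the two sides, and the normal derivative changes from $-D_\al f$ to $D_\al f$. So the slope does not increase.
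\end{proof}

For $\al\in\Pi$ and $r>0$ put
$$C_\al(r)=\{\xi\in C\mid\bra\beta,\xi\ket\ge r\text{ for all }\beta\in\Pi\setminus\{\al\}\}.$$

\begin{pr}\label{pr;convex}
Let $N$ be a triple.

\smallskip\noindent
\textup{(i)} Suppose that $R\neq\emptyset$ and that, for some $r$, the form $Q_\xi$ satisfies HR on $\bigcup_\al C_\al(r)$. Then $N$ is polarized.

\smallskip\noindent
\textup{(ii)} If $N$ is polarized, then $\Phi$ is Lipschitz on $C$, with a constant depending only on the type.
\end{pr}
\begin{proof}
Let $G\subseteq C$ be the locus where HR holds. By Lemmas \ref{lem;var} and \ref{lem;wall}, we can apply Lemma \ref{lem;reflect} to $\Phi-(\tr E)\bra\rho,\cdot\ket$. Let $\Psi$ be the resulting function on $\Omega=WG$. At a boundary point of $G$ in $C$ one of the determinants vanishes. So $\Psi$ tends to $-\infty$ at every boundary point of $\Omega$.

(i) We claim that each connected component of $\Omega$ is convex. Let $\xi(\cdot)$ be a path in $\Omega$. The set of $b$ for which the segment $[\xi(0),\xi(b)]$ lies in $\Omega$ is open. On these segments, by concavity, $\Psi$ is bounded below by its minimum on the path. So the set is also closed, and the claim follows.

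The sets $C_\al(r)$ are convex and have a common point, and $C_\al(r)$ meets the wall of $\al$. Hence $W\bigcup_\al C_\al(r)$ is connected. Its convex hull is $V$, so $\Omega=V$.

(ii) Here $\Psi$ is concave on $V$. For $x\in C$, the determinant of $Q_{rx}$ on $F_p$ is a non-zero exponential polynomial in $r$. Its exponents are real and at most $\delta_0|x|\dim N$ in absolute value. So $\lim_{r\to\infty}\Psi(rx)/r\ge-c|x|$, with $c$ depending only on the type. By invariance this holds for all $x\in V$. The derivative of a concave function in the direction $x$, at any point, is at least this limit. Hence $\Psi$ is $c$-Lipschitz.
\end{proof}

\subsection{Limits}
We say that a sequence of triples \emph{converges} if they are realized on one vector space, with $F$ and the $e_\mu$ fixed, so that the forms and the operators of all $a\in A$ converge.

\begin{pr}\label{pr;limit}
\textup{(i)} Suppose that polarized triples converge to a triple $N$, and that for one $\xi\in C$ the form $Q_\xi$ of $N$ is non-degenerate on every $F_p$. Then $N$ is polarized.

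\smallskip\noindent
\textup{(ii)} Every sequence of polarized triples of the same type has a subsequence which, in suitable bases, converges to a polarized triple.
\end{pr}
\begin{proof}
(i) The functions $\Phi$ of the sequence are bounded at $\xi$. By Proposition \ref{pr;convex}(ii) they are bounded at every point of $C$. So no determinant vanishes in the limit.

(ii) All bounds below depend only on the type. Let $x\in C$ with $|x|\le1$. By Lemma \ref{lem;var} and Proposition \ref{pr;convex}(ii),
$$\int_0^1\|x_1\|^2_{rx}\,dr=D_x\Phi(0)-D_x\Phi(x)$$
is bounded, where the subscript $rx$ indicates the metric $h_{rx}$. By \eqref{eq;x}, so is the integral of $\|x\|_{rx}^2=\|x-2x_1\|_{rx}^2$. The formula for $\dot h$ now shows that the metrics $h_{rx}$, $0\le r\le1$, are uniformly equivalent. Hence $\|x\|$ is bounded at $\xi=0$. Since $C$ spans $V$, this holds for every fixed $x\in V$.

We apply Lemma \ref{lem;wall} at $\xi=0$, for each $\al\in\Pi$. The operator $\iota$ is unitary. The norm of $u_{-1}$ is bounded by part (iii) of that lemma. So is the norm of $u_0$, because $\|u_0\|^2-\|u_{-1}\|^2=\tr(uu^\dagger)$ is the trace of $\al$ on a sum of spaces $e_\mu N$. Every root is a bounded operator with eigenvalues in $[-1/2,1/2]$, so $(1-\al)^{-1}$ and $\Delta^{-1}$ are bounded. On $N_{(-2)}$, $N_{(0)}$ and $N_{(1)}$ the generator $\tau_s$ equals $(1-\al)^{-1}(\iota-1)$, $\iota$ and $u-u^\dagger$ respectively. Thus all generators of $A$ are bounded.

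Choose $h_0$-orthonormal bases adapted to $\bigoplus e_\mu N^p$. Then $F$, the $e_\mu$ and $Q_0$ are constant, and a subsequence converges to a triple. It is polarized by (i).
\end{proof}

\begin{lem}\label{lem;unit}
Let $N$ be a nilpotent polarized triple. There is a dense open set of $x\in C$ with the following property. If $f=\sum f_\mu e_\mu$, where the $f_\mu\in\hat S$ are real and $f_\mu(0)>0$, then $Q(fe^{rx}\cdot,\cdot)$ satisfies HR for all large $r$.
\end{lem}
\begin{proof}
Here $\Phi$ is the logarithm of the absolute value of a polynomial in $\xi$. Take $x$ at which the top homogeneous part of this polynomial does not vanish. Then the Hessian of $\Phi$ at $rx$ is $O(r^{-2})$. By Lemma \ref{lem;var} and \eqref{eq;x}, every element of $V$ has norm $O(1/r)$ for $h_{rx}$. So $f\Delta^{-1}=\sum f_\mu(0)e_\mu+O(1/r)$ in this norm. In an orthonormal basis adapted to $\bigoplus e_\mu N^p$, the form $Q_{rx}(f\Delta^{-1}\cdot,\cdot)$ therefore tends to a fixed form satisfying HR.
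\end{proof}

\subsection{Semisimplicity}\label{ss;ss}
\begin{thm}\label{th;ss}
A nilpotent polarized triple is an orthogonal direct sum of simple polarized triples. On each of these, $F$ is the filtration associated with a grading by order.
\end{thm}
\begin{proof}
Let $N'\subseteq N$ be a submodule, $P$ the $h_\xi$-orthogonal projection onto it, and $\psi(\xi)=\log\det h_\xi|_{N'}$. For $x\in V$ we have $(1-P)xP=0$ and $\tr(Px)=0$, and $x-2x_1$ is self-adjoint for $h_\xi$. So \eqref{eq;proj} and Lemma \ref{lem;var} give
$$\dot\psi=-2\tr(Px_1),\qquad\dot P=-2Px_1^*(1-P),$$
and then
\begin{equation}\label{eq;psi2}
\ddot\psi=4\|(1-P)x_1P\|^2-2\tr(P[x_1^*,x_1])=2\|[P,x_1]\|^2.
\end{equation}

Next let $\xi\in C$ lie on the wall of $\al\in\Pi$. The $e_\mu$ and $\iota$ are self-adjoint for $h_\xi$ and preserve $N'$, so they commute with $P$. By Lemma \ref{lem;wall}(i), the spaces $N_{(-2)}$ and $N_{(0)}$ contribute nothing to $\tr(P\al_1)$. On $N_{(1)}$ we have $\al_1=-[u_0,u_{-1}^*]$. Since $u$ and $u^\dagger$ preserve $N'$,
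\begin{equation}\label{eq;blocks}
\begin{aligned}
(1-P)u_{-1}P&=-(1-P)u_0P,\\
Pu_{-1}(1-P)&=Pu_0(1-P).
\end{aligned}
\end{equation}
Therefore
\begin{equation}\label{eq;psi1}
D_\al\psi=2\tr(P[u_0,u_{-1}^*])=2\|[P,u_0]\|^2\ge0.
\end{equation}

By Lemma \ref{lem;reflect}, $\psi|_C$ extends to a $W$-invariant convex function on $V$. As $N$ is nilpotent, $h_\xi$ is rational in $\xi$, so this function is $O(\log r)$ along each ray from the origin. Hence it is constant, and \eqref{eq;psi2} and \eqref{eq;psi1} vanish at $\xi=0$. There $P$ commutes with $x_1$. It then commutes with the self-adjoint operator $x-2x_1$, which preserves $N'$, and hence with $x$. By \eqref{eq;blocks} it commutes with $u$ and $u^\dagger$. So $P$ commutes with $A$, and $N$ is semisimple.

Write $N=\bigoplus_LL\otimes M_L$ and grade each $L$ by order. The homogeneous matrix units of $\bigoplus\End L$ lift to homogeneous elements of $A$. It follows that $F$ is the direct sum of the tensor products of the grading filtration on $L$ with some filtration on $M_L$.

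The lowest non-zero step of $F$ contains a vector $v\otimes m\ne0$ with $v\in L$ homogeneous, and then $m$ lies in the lowest step of $M_L$. This vector is not isotropic for $Q_0$. So $Q$ is non-zero, hence non-degenerate, on the simple module $L\otimes m$. The orthogonal projection onto $L\otimes m$ is $A$-linear, so it comes from a projection $M_L\to\C m$. It therefore preserves $F$. We split off $L\otimes m$ and continue by induction.
\end{proof}

\section{Induced forms and the Jantzen filtration}

\subsection{Induction of triples}\label{ss;ind}
Let $\gamma\in V$ be such that $-\gamma$ is $J$-dominant and $|\gamma|\le\delta_0/2$. Choose a ball $\mathcal B$ with centre $\gamma$ and radius at most $\delta_0/2$, so small that the balls $w\mathcal B$ $(w\in W^J)$ are disjoint and the roots in $R^+\setminus R_J$ are negative on $\mathcal B$.

Let $M$ be a triple for $A_J$ with eigenvalues in $\mathcal B$. Put
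$$N=A\otimes_{A_J}M=\bigoplus_{w\in W^J}\tau_wM,\qquad F_pN=\bigoplus_{w,\mu}\tau_we_\mu F_{p-\ord\tau_we_\mu}M.$$
Then $F_pN$ is the sum of the spaces $aF_{p-\ord a}M$ over all homogeneous $a\in A$. Let $N_w$ be the sum of the generalized eigenspaces of $V$ with eigenvalues in $w\mathcal B$. By Lemma \ref{lem;basis}, $N=\bigoplus N_w$ and $N_1=M$. The projection $\prj:N\to M$ is $A_J$-linear. Define
\begin{equation}\label{eq;form}
Q(n,a\otimes v)=Q_M(\prj(a^\dagger n),v)\qquad(n\in N,\ a\in A,\ v\in M).
\end{equation}
The $N_w$ are orthogonal for any contravariant sesquilinear form. So $Q$ is the unique such form extending $Q_M$, and in particular it is Hermitian. For $v\in M$ let $U_wv$ be the component of $\tau_wv$ in $N_w$.

\begin{lem}\label{lem;tri}
\textup{(i)} The map $U_w:M\to N_w$ is bijective. We have $xU_w=U_ww^{-1}(x)$ for $x\in V$, and $\tau_wv-U_wv\in\bigoplus_{y<w}N_y$.

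\smallskip\noindent
\textup{(ii)} There are real rational functions $f_{w,\mu}$, regular and positive on $\mathcal B$, such that for $v,v'\in e_\mu M$
$$Q(U_wv,U_wv')=(-1)^{\ord\tau_we_\mu}Q_M(f_{w,\mu}v,v').$$
\end{lem}
\begin{proof}
Part (i) follows from Lemma \ref{lem;basis}. For (ii) we use induction along the reduced expression. Let $w=sy>y$ and $\nu=y\mu$. Then $y\in W^J$ and $y^{-1}\al\in R^+\setminus R_J$, so $\al$ has negative eigenvalues on $N_y$.

On $e_\nu N_y$ put $\tau^\sharp=\tau_s-\al^{-1}=-\al^{-1}s$ if $d(\al,\nu)=-2$, and $\tau^\sharp=\tau_s$ otherwise. Then $\tau^\sharp$ takes values in $N_w$. For $y'<y$, the space $\tau_sN_{y'}$ has eigenvalues in $y'\mathcal B\cup sy'\mathcal B$, so it has no component in $N_w$. Hence $U_w=\tau^\sharp U_y$. By \eqref{eq;dagger} we have $Q(\tau^\sharp n,\tau^\sharp n')=Q(gn,n')$, where
$$g=-\al^{-2},\quad1,\quad-\al,\quad\al$$
according as $(m(\al,\nu),m(-\al,\nu))$ is $(-1,-1)$, $(0,0)$, $(1,0)$, $(0,1)$. In each case the sign of $g$ on $y\mathcal B$ is $(-1)^{m(-\al,\nu)}=(-1)^{\ord\tau_se_\nu}$.
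\end{proof}

Thus $Q$ is non-degenerate and $\Ind M=(N,F,Q)$ is a triple. The construction preserves orthogonal direct sums and convergence. It is transitive, by the uniqueness of the form.

The assignment $x\mapsto x+\bra x,\gamma\ket$, with the $e_\mu$ and $\tau_s$ fixed, defines an automorphism of $A_J$. It commutes with $\dagger$ and does not raise the order. We write $M^\gamma$ for the twist by it of a triple $M$ with sufficiently small eigenvalues.

\subsection{The principal series}
For $\lm\in\cO$ and $\gamma\in V$, let $\C_{\lm,\gamma}=\C v$ be the triple for $A_\emptyset$ on which $e_\lm$ acts by $1$ and $x\in V$ acts by $\bra x,\gamma\ket$, with $Q(v,v)=1$ and $F$ jumping at $0$.

\begin{pr}\label{pr;ps}
If $-\gamma$ lies in the interior of $C$ and $|\gamma|\le\delta_0/2$, then $\Ind\C_{\lm,\gamma}$ is polarized.
\end{pr}
\begin{proof}
We may assume $R\neq\emptyset$. By Proposition \ref{pr;convex}(i) it suffices to fix $\al\in\Pi$ and prove HR on $C_\al(r)$ for large $r$. Choose reduced expressions so that $\tau_{sw}=\tau_s\tau_w$ whenever $sw>w$.

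The vectors $v_w=U_wv$ form an orthogonal basis of eigenvectors. By Lemma \ref{lem;tri}, $q_w=Q_0(v_w,v_w)$ has sign $(-1)^{\ord\tau_we_\lm}$. Up to a positive rescaling of the basis, the Gram matrix of $Q_\xi$ on the vectors $\tau_wv$ is that of $Q_0$ on the vectors
$$b_w=e^{(\xi-\bra w\gamma,\xi\ket)/2}\tau_wv.$$
The coefficient of $v_y$ in $b_w$, for $y<w$, is a constant times $e^{-\bra w\gamma-y\gamma,\xi\ket/2}$. Unless $y=sw$, the vector $w\gamma-y\gamma$ is not a multiple of $\al$. By \eqref{eq;bruhat} the coefficient then tends to $0$ as $r\to\infty$, uniformly on $C_\al(r)$.

Consider a pair $w<sw$. We have $b_w=v_w+o(1)$. If $d(\al,w\lm)\neq-2$, then also $b_{sw}=v_{sw}+o(1)$, and the limit block is diagonal and satisfies HR. Suppose that $d(\al,w\lm)=-2$, and put $a=-\bra\al,w\gamma\ket\in(0,1/2]$. The proof of Lemma \ref{lem;tri} and the definition of $\Delta$ give
$$b_{sw}=v_{sw}-\frac{\kappa}{a}v_w+o(1),\qquad q_{sw}=-\frac{1+a}{a^2(1-a)}\,q_w,$$
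where $\kappa=e^{-\bra sw\gamma-w\gamma,\xi\ket/2}\in(0,1]$. Here $\ord\tau_{sw}e_\lm=\ord\tau_we_\lm-1$. Omitting the terms $o(1)$, the block has determinant $q_wq_{sw}$, and its diagonal entry at $sw$ is
$$q_{sw}\Bigl(1-\kappa^2\,\frac{1-a}{1+a}\Bigr).$$
This has the sign of $q_{sw}$. So the block satisfies HR for every $\kappa\in[0,1]$.

Thus the Gram matrix is uniformly close to a compact family of block diagonal matrices satisfying HR. It therefore satisfies HR for large $r$.
\end{proof}

\subsection{General induced modules}
\begin{thm}\label{th;ind}
Every simple nilpotent $A_J$-module $\sigma$ underlies a polarized triple, filtered by a grading by order. If $-\gamma$ is $J$-dominant and $|\gamma|<\delta_0/2$, then $\Ind\sigma^\gamma$ is polarized.
\end{thm}
\begin{proof}
The module $\sigma$ is a quotient of $A_J\otimes_{A_\emptyset}\C_{\lm,0}$ for some $\lm$. For small $\varepsilon>0$ let $M_\varepsilon$ be the triple for $A_J$ induced from $\C_{\lm,-\varepsilon\rho}$. It is polarized by Proposition \ref{pr;ps}. By Proposition \ref{pr;limit}(ii), along some sequence $\varepsilon\to0$ the $M_\varepsilon$ converge to a nilpotent polarized triple $M$. Taking limits of traces, we see that $M$ has the same composition factors as $A_J\otimes\C_{\lm,0}$. By Theorem \ref{th;ss}, $\sigma$ is an orthogonal summand of $M$. This proves the first assertion.

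It remains to show that $N=\Ind M^\gamma$ is polarized. It is the limit of the triples $\Ind M_\varepsilon^\gamma=\Ind\C_{\lm,\gamma-\varepsilon\rho}$, which are polarized by Proposition \ref{pr;ps}. By Proposition \ref{pr;limit}(i), we need only one $\xi\in C$ for which $Q_\xi$ is non-degenerate on every $F_pN$.

Take $\xi=rx$ with $x$ generic in the interior of $C$. By Lemma \ref{lem;tri}(i) and \eqref{eq;bruhat}, for $w\in W^J$ and $v\in M$ we have
$$e^{r(x-\bra w\gamma,x\ket)/2}\tau_wv=U_we^{rw^{-1}(x)/2}v+O(e^{-cr})$$
with $c>0$. On the right, $V$ acts on $M$ by the untwisted, nilpotent action. So after rescaling, the Gram matrix of $Q_{rx}$ on $F_pN$ is exponentially close to a block diagonal matrix with entries polynomial in $r$.

By Lemma \ref{lem;tri}(ii), each block is the Gram matrix of a form $\pm Q_M(fe^{rw^{-1}(x)}\cdot,\cdot)$ on a space $e_\mu F_{p'}M$, where $f$ is a real power series with $f(0)>0$. The vector $w^{-1}(x)$ is generic in the dominant chamber of $R_J$. By Lemma \ref{lem;unit}, the determinant of each block is a non-zero polynomial in $r$. Hence $Q_{rx}$ is non-degenerate on every $F_pN$ for large $r$.
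\end{proof}

\subsection{Proof of Theorem \ref{th;main}}\label{ss;proof}
Part (i) is contained in Theorem \ref{th;ind} with $J=\Pi$. We fix polarizations of $\sigma$ and of all simple nilpotent $A$-modules.

\smallskip\noindent
\emph{Step 1: the graded family.} Put $z=-t$, $\ord z=1$ and $\deg z=2$. Let $x\in V$ act on $\sigma[z]$ by $x-z\bra x,\eta\ket$, and put $X[z]=A\otimes_{A_J}\sigma[z]$. For $\al\in J$, the element $\tau_s$ is expressed through $T_s$, the $e_\mu$ and power series in $\al$, so it is unaffected by the twist. Hence $X_\oo$ is the completion of $X[z]$. By Lemma \ref{lem;basis}, $H$ and $A$ span the same $\oo$-submodule of $\End X_\oo$.

The projection $\prj$ is a polynomial in $x/z$ for generic $x\in V$, so it is homogeneous. Formula \eqref{eq;form}, with $z$ treated as real, defines a contravariant form on $X[z]$ such that
$$Q(v,v')\in\C z^{(\deg v+\deg v')/2}$$
for homogeneous $v,v'$. The form is zero when the exponent is not an integer. Moreover
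$$X_\oo^j=\{v\in X_\oo\mid Q(v,X_\oo)\subseteq z^j\oo\}.$$
Specializing $z$ to a small positive number gives the triple $X_z=\Ind\sigma^{-z\eta}$, which is polarized by Theorem \ref{th;ind}. Its subspace $F_p$ is spanned by the images of the elements of order at most $p$.

\smallskip\noindent
\emph{Step 2: multiplicity spaces.} Fix a simple nilpotent module $L$ and a non-zero homogeneous vector $v_0\in e_\mu L$, of order $p_0$ and degree $d_0$. The degree zero part of $e_\mu Ae_\mu$ is finite-dimensional, so idempotents lift to it. Hence it contains an idempotent $e$ which acts on $L$ as a projection onto $\C v_0$ and kills the other simple modules. By (i), $e^\dagger$ also kills the other simple modules, and $e^\dagger L$ is a line of degree $-d_0$.

Choose $b\in A$ of degree $-2d_0$ with $Q_L(bv_0,v_0)=(-1)^{p_0}$, and put $a=e^\dagger(b+b^\dagger)e/2$. For any triple $N$, consider the Hermitian form $B=Q(a\cdot,\cdot)$ on $eN$, with the filtration $eF_p$.

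If $N$ is nilpotent and polarized, then $B$ satisfies HR. Indeed, by Theorem \ref{th;ss} we may assume that $N=L$, with the order shifted by some $i$. Looking at the lowest step of $F$, we see that the form of $N$ is a positive multiple of $(-1)^iQ_L$. So $B$ has sign $(-1)^{p_0+i}$ on the line $eN$, as required.

By Proposition \ref{pr;limit}(ii), along some sequence $z\to0$ the triples $X_z$ converge to a nilpotent polarized triple. Since $e$ is an idempotent preserving $F$, the subspaces $eF_p$ converge as well. As HR is an open condition, $B$ satisfies HR on $eX_z$ for some $z>0$.

\smallskip\noindent
\emph{Step 3: the filtration.} Choose a homogeneous $\C[z]$-basis $v_1,\dots,v_l$ of $eX[z]$, of degrees $d_0+j_1\le\dots\le d_0+j_l$. The $j_i$ have the same parity, and $B(v_i,v_{i'})\in\C z^{(j_i+j_{i'})/2}$. By Step 2 all leading principal minors of this matrix are non-zero. The Gram--Schmidt process subtracts from $v_i$ multiples of $z^{(j_i-j_{i'})/2}v_{i'}$ with $i'<i$, so it stays inside $eX[z]$. We may therefore assume that the basis is orthogonal, and then
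\begin{equation}\label{eq;diag}
B(v_i,v_i)=c_iz^{j_i},\qquad(-1)^{\ord v_i}c_i>0.
\end{equation}

The map $a:eX\to e^\dagger X$ is bijective, because it is so on every composition factor. By Nakayama's lemma $aeX_\oo=e^\dagger X_\oo$. For $v\in eX_\oo$ we thus have $Q(v,X_\oo)=Q(v,e^\dagger X_\oo)=B(v,eX_\oo)$. Now \eqref{eq;diag} gives
$$eX^j=\bigoplus_{i\ge j}(eX)_{d_0+i},$$
where the subscript denotes the degree. A submodule of $X$ is generated by its images under the idempotents $e$ attached to the various $L$. So the filtration is finite and independent of $\eta$. Moreover
$$[\gr_jX:L]=\dim(eX)_{d_0+j}=[X:L\bra j\ket].$$
This proves (iii) and (iv).

\smallskip\noindent
\emph{Step 4: the layers.} The form $z^{-j}Q$ on $X_\oo^j$ induces a contravariant form $Q^{(j)}$ on $\gr_jX$. By \eqref{eq;diag}, $Q^{(j)}(a\cdot,\cdot)$ is definite on $e\gr_jX$. Hence $Q^{(j)}$ is non-zero, and so non-degenerate, on every submodule isomorphic to $L$. As $L$ is arbitrary, every simple submodule of $\gr_jX$ is a direct summand. This proves (ii).\qed

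\section{Applications}

\subsection{The multiplicity formula}\label{ss;mult}
Let $\mathbf v$ be an indeterminate, and put
$$P_{X,L}(\mathbf v)=\sum_j[\gr_jX:L]\,\mathbf v^j.$$
For a simple module $L$ of $H$ or $H_J$, define $\ch_\mu L$ without reference to a grading, as follows. Take a generic $x\in V$, acting as a nilpotent operator on the generalized weight space $e_\mu L$. Let each Jordan block of size $l$ contribute $\mathbf v^{l-1}+\mathbf v^{l-3}+\dots+\mathbf v^{1-l}$.

\begin{cor}
The polynomial $\ch_\mu L$ is the graded dimension of $e_\mu L$. For every $\mu\in\cO$,
$$\sum_LP_{X,L}(\mathbf v)\ch_\mu L=\sum_{w\in W^J}\mathbf v^{d(w,w^{-1}\mu)}\ch_{w^{-1}\mu}\sigma,$$
where $d(w,\nu)=\sum d(\al,\nu)$, summed over $\al\in R^+$ with $w\al\notin R^+$.
\end{cor}
\begin{proof}
By Lemma \ref{lem;unit} there is $x\in V$ for which $Q_L(e^x\cdot,\cdot)$ is non-degenerate on $(e_\mu L)_{\le i}$ for all $i$. This says that $e^x$ induces bijections $(e_\mu L)_{\le i}\to e_\mu L/(e_\mu L)_{<-i}$. These maps respect a decomposition into graded Jordan blocks, so every block is symmetric about degree $0$. Equivalently, $x^i$ maps degree $-i$ bijectively to degree $i$ for all $i\ge0$, which is a Zariski open condition on $x$. This proves the first assertion. The second follows from Theorem \ref{th;main}(iv), since $\deg\tau_we_\nu=d(w,\nu)$.
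\end{proof}

\subsection{Intertwining operators and standard modules}\label{ss;std}
Let $j_0$ be the largest integer with $X^{j_0}=X$. The leading term at $t=0$ of the intertwining operator is a map $X\to\Hom_{H_J}(H,\sigma)$ with kernel $X^{j_0+1}$. So Theorem \ref{th;main}(ii) gives the following extension of a result of \cite{Dr} for $GL_n$.

\begin{cor}
For every simple $\sigma$ and every $J$-dominant $\eta$, the leading term of the intertwining operator has semisimple image.
\end{cor}

Suppose now that $\sigma$ and $X/\sigma$ have no common $\cS$-weight. The standard modules of the Langlands classification have this property \cite{Ev,KR}. Then $\prj$ is defined over $\oo$, so $X^0=X$. Moreover $X^1$ is the largest submodule which meets $\sigma$ trivially, and it is therefore the unique maximal submodule.

\begin{cor}
In this situation let $L_0$ be the simple quotient of $X$. Then $P_{X,L_0}=1$, and $P_{X,L}\in\mathbf v\Z_{\ge0}[\mathbf v]$ for $L\not\cong L_0$.
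\end{cor}
\begin{proof}
The quotient $L_0=\gr_0X$ contains $\sigma$, so it is not a composition factor of $X^1$.
\end{proof}

For equal parameters, real central character and rational dominant $\eta$, the Main Theorem of \cite{Ci} expresses $P_{X,L}$ through local intersection cohomology. By Theorem \ref{th;main}(iii), that formula holds for every real dominant $\eta$.

\subsection{Signatures}\label{ss;sign}
Consider case (D) with $k$ real and $\cO\subset V$. Let $\bullet$ be the conjugate-linear anti-involution of $H$ which fixes the $T_s$ and the elements of $V\subset\cS$. The next statement is an analogue of the signature rule of \cite{ALTV} for real groups; compare \cite[\S6]{BC}.

\begin{cor}
Each simple $L$ has a non-degenerate $\bullet$-invariant Hermitian form $Q_L^\bullet$. The module $X_\kk$ has one whose restriction to $\sigma_\oo$ is $\oo$-valued and non-degenerate modulo $t$. The form that it induces on the $L$-isotypic part of $\gr_jX$ is a direct sum of copies of $\pm(-1)^{\lfloor j/2\rfloor}Q_L^\bullet$, where the sign $\pm$ does not depend on $j$.
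\end{cor}
\begin{proof}
Put $\omega'=\prod_{\al\in R^+}c_\al^{-1}$. Since $c_\al\omega'$ is $s$-invariant for $\al\in\Pi$, we have $h^\bullet=\omega'^{-1}h^\circ\omega'$ for $h\in H$. The quotient $\omega'/\omega$ is the product of a real unit $g\in\bigoplus\hat Se_\mu$ and the central element $\sum_\mu e_\mu\prod\beta^2$, where $\beta$ runs over the positive roots with $m(\beta,\mu)=-1$. Hence the $\bullet$-invariant forms are exactly the forms $Q(g\cdot,\cdot)$ with $Q$ contravariant.

The stated normalization determines the form on $X_\kk$ up to a real unit of $\oo$. The assertion now follows from \eqref{eq;diag}, because the $j_i$ have the same parity and $\ord v_i-j_i/2$ is constant.
\end{proof}

\subsection{Remarks on the hypotheses}\label{ss;limits}
The dominance of $\eta$ cannot be dropped. Williamson \cite{Wi} found regular non-dominant directions which change the Jantzen filtration of a Verma module, and Ciubotaru \cite{Ci} transferred the example to a degenerate affine Hecke algebra of type $A$. As noted there, \cite[Proposition 5.3.2]{Su} therefore fails for some non-dominant directions.

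In case (D), Theorem \ref{th;main} has no other hypothesis. In case (A), the assumption \eqref{eq;hyp} enters through Lemma \ref{lem;wall}(ii). We have not been able to remove it, so $q=-1$ is not covered. For unequal parameters that do admit a geometric realization, we have not identified the graded decomposition numbers in Theorem \ref{th;main}(iv) with intersection cohomology polynomials.

\end{document}
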